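\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\frg}{\mathfrak g}
\newcommand{\frh}{\mathfrak h}
\newcommand{\frp}{\mathfrak p}
\newcommand{\frl}{\mathfrak l}
\newcommand{\fru}{\mathfrak u}
\newcommand{\frt}{\mathfrak t}
\newcommand{\frT}{\mathfrak T}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sX}{\mathsf X}
\newcommand{\DD}{\mathbb D}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\tA}{\widetilde A}
\newcommand{\GL}{\mathrm{GL}}
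\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Comm}{Comm}

\title[Closed interfaces and commuting schemes]{Closed interfaces and commuting schemes in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the commuting scheme of a reductive Lie algebra is normal and Cohen--Macaulay in every pretty good characteristic, as conjectured by Sempliner and Yang, and that all of its Koszul homology is Cohen--Macaulay. In particular, the Artin--Hochster conjecture on commuting matrices holds over every field and over $\ZZ$. The proof evaluates functors that resemble the closed interfaces of the Oblomkov--Rozansky field theory.
\end{abstract}

\maketitle

\section{Introduction}

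Let $G$ be a connected reductive group of rank $r$ over a field $k$ of characteristic $p\ge0$, with Lie algebra $\frg$ and Weyl group $W$. The commuting scheme $\cC_G\subset\frg\times\frg$ is cut out by the equation $[X,Y]=0$. Its coordinate ring is the zeroth homology of the Koszul algebra
\begin{equation}\label{eq:K}
K_G=k[\frg\times\frg]\otimes\Lambda^\bullet\frg^*,\qquad d\xi=\xi([X,Y]),\qquad A^G_i:=H_i(K_G).
\end{equation}
A conjecture attributed to Artin and Hochster says that $\cC_{\GL_n}$ is reduced and Cohen--Macaulay. Sempliner and Yang \cite[Conjecture 1.1]{SY} extend it as follows: $\cC_G$ should be normal and Cohen--Macaulay whenever $p$ is pretty good for $G$.

Here $p$ is \emph{pretty good} \cite{He} for a root datum $(\sX,\Phi,\sX^\vee,\Phi^\vee)$ if it is a good prime and the groups $\sX/\ZZ\Phi$ and $\sX^\vee/\ZZ\Phi^\vee$ have no $p$-torsion. Equivalently, $\sX/\ZZ\Psi$ and $\sX^\vee/\ZZ\Psi^\vee$ have no $p$-torsion for all $\Psi\subset\Phi$. We count $p=0$ as pretty good. Very good primes are pretty good, and every prime is pretty good for $\GL_n$. Our main result proves the conjecture in a stronger form.

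\begin{theorem}\label{thm:main}
If $p$ is pretty good for $G$, then $\cC_G$ is geometrically integral, geometrically normal and Cohen--Macaulay of dimension $\dim G+r$. Moreover, $A_0^G,\dots,A^G_r$ are maximal Cohen--Macaulay modules on $\cC_G$.
\end{theorem}

Irreducibility is due to Richardson \cite{Ri} for $p=0$ and to Levy \cite{Le} for $p>0$. Ginzburg \cite{Gi} used Hodge modules to show that over $\mathbb C$ the normalization of the commuting variety is Cohen--Macaulay. The closest earlier work is \cite{SY}, where normality and the Cohen--Macaulay property are proved under a restriction on the characteristic, by approximating $\cC_G$ with $q$-commuting schemes. An elementary proof for $\GL_n$ was announced in the preprint \cite{SXY}. Later work such as \cite{BC} still treats the question as open, and we do not use that preprint.

We claim no novelty for the first assertion of the theorem when $p$ is zero or large. The point of this paper is the case where $p$ divides $|W|$, which to our knowledge was open. For $\GL_n$ these are the primes $p\le n$. Some hypothesis on $p$ is needed, since the commuting scheme of type $G_2$ is not Cohen--Macaulay for $p=2$ \cite{Go}.

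The theorem has consequences in three directions: integral models, invariant theory, and commuting pairs in the group.

\begin{theorem}\label{thm:app}\leavevmode
\begin{enumerate}
\item The scheme of pairs of commuting $n\times n$ matrices over $\ZZ$ is flat, integral, normal and Cohen--Macaulay. Its Koszul homology is $\ZZ$-flat and commutes with base change.
\item If $k=\bar k$ and $p$ is pretty good, then restriction to a Cartan subalgebra is an isomorphism $k[\cC_G]^G\cong k[\frt\times\frt]^W$.
\item If $k=\bar k$ and $p$ is pretty good, then the scheme $\Comm_G=\{gh=hg\}\subset G\times G$ is normal and Cohen--Macaulay.
\end{enumerate}
\end{theorem}

In characteristic zero, part (2) is a theorem of Li, Nadler and Yun \cite{LNY}.

\subsection{Evaluation of closed interfaces}
Our method has a parallel in the work of Oblomkov and Rozansky \cite{OR}, whose terminology we borrow. They join commuting varieties of different sizes by interfaces, close the interfaces up around a circle, and compute the result by cutting the picture in two ways. For a parabolic subgroup $P\subset G$ with Levi quotient $L$, our interface is the functor
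\begin{equation}\label{eq:E}
\sE_P^G(M)=R\Ind_P^G(K_P\otimes_{K_L}M)
\end{equation}
from equivariant dg $K_L$-modules to equivariant dg $K_G$-modules. Comparing the two cuts shows that $\sE_P^G(K_L)$ has no cohomology in positive degrees. From this we deduce the following statement, which contains the Cohen--Macaulay part of theorem~\ref{thm:main} as the case $P=G$.

\begin{theorem}\label{thm:par}
Let $k=\bar k$ and let $p$ be pretty good. For all $P$ and $0\le i\le r$, the complex $\sE_P^G(A^L_i)$ is a maximal Cohen--Macaulay module on $\cC_G$ placed in degree zero.
\end{theorem}

The induction also determines the intermediate Koszul homology of commuting matrices.

\begin{theorem}\label{thm:middle}
Let $k=\bar k$ have any characteristic, let $0<i<m$, and let $P\subset\GL_m$ have Levi quotient $\GL_{m-i}\times\GL_i$. There is an isomorphism of equivariant graded modules
\[
A_i^{\GL_m}\cong\sE_P^{\GL_m}\bigl(A_0^{\GL_{m-i}}\boxtimes A_i^{\GL_i}\bigr).
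\]
\end{theorem}

\subsection{A uniform view of the small primes}
There are natural maps
\[
K_G\xrightarrow{\ \eta\ }\sE_P^G(K_L)\xrightarrow{\ \tau\ }K_G .
\]
We call their composition a \emph{bubble}. On homology it is multiplication by $[W:W_L]$. If $G$ is quasi-simple and $p$ is very good, the table gives a proper Levi subgroup for which this number is invertible.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c|c|c|c|c|c}
G&A_{m-1}&B_m,C_m&D_m&E_6&E_7&E_8&F_4&G_2\\ \hline
L&A_{m-2}&A_{m-1}&A_{m-1}&D_5&A_6&E_7&B_3&A_1\\
{[W:W_L]}&m&2^m&2^{m-1}&27&576&240&24&6
\end{array}
\end{equation}
If $G=\GL_m$ and $m$ is a power of $p$, the bubbles of all proper parabolic subgroups vanish. In this case we insert an odd class between $\eta$ and $\tau$. The result is multiplication by the cycle $\Tr\in\frg^*$, which expresses the identity $\Tr[X,Y]=0$. This cycle is a free exterior generator of the Koszul homology in every characteristic, and this is enough to split off the homology.

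Section~\ref{sec:phys} recalls the picture from \cite{OR} that parallels the argument. In section~\ref{sec:math} we construct the interfaces and study their composition and duality. The vanishing theorem is proved in section~\ref{sec:cats}. In section~\ref{sec:defects} we evaluate the bubbles and prove theorems~\ref{thm:main}, \ref{thm:par} and~\ref{thm:middle}. Theorem~\ref{thm:app} is proved in section~\ref{sec:app}.

\section{Field theory background}\label{sec:phys}

This section is motivation only. The theory of \cite{OR} is set up for $\GL_n$ over $\mathbb C$, and our proofs do not rely on its statements.

\subsection{Interfaces between commuting varieties}
In the unframed theory of \cite{OR}, a region with label $n$ has the commuting variety of $\mathfrak{gl}_n$ as its target. A circle in this region is assigned the matrix factorizations of $\Tr Z(\Ad_gX-X)$, see \cite[\S5.3]{OR}. By Koszul duality in $Z$, these are modules over the Koszul algebra of the equation $\Ad_gX=X$. Near $g=1$ this is the algebra \eqref{eq:K}. Neighboring regions are separated by interfaces, and parallel interfaces fuse into one that is built from a flag variety \cite[\S\S5.2, 6.1]{OR}. The functor \eqref{eq:E} models the passage across such a fused interface, closed up into a circle.

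\subsection{Two cuts}
A circular interface can be cut transversally or along a concentric circle. In \cite[\S5.5]{OR} the first cut gives a trace in the category attached to the flag variety, and the second gives the cohomology of a complex on the target. Their agreement is used there to compute link homology. Our argument resembles the case of the trivial braid, read in the opposite direction, so that a bound on the trace gives information about the target.

\section{Mathematical setting}\label{sec:math}

In this section we define the interfaces and establish their formal properties. Theorem~\ref{thm:main} can be checked after extension of scalars, so from now on $k=\bar k$. Unless stated otherwise, a reductive group is connected and $p$ is pretty good for it. This class is closed under products and under passage to Levi subgroups. We call a complex \emph{connective} if it has no cohomology in positive degrees.

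\subsection{Standard groups}
Call two reductive groups \emph{equivalent} if they are joined by a chain of \'etale central isogenies. An equivalence identifies the Lie algebras, the adjoint groups and the flag varieties, and it induces equivalences of Levi subgroups. Call a group \emph{standard} if it is a product of general linear groups and of simply connected quasi-simple groups for which $p$ is very good. The next statement is a variant of a result of Herpel \cite{He}.

\begin{proposition}\label{prop:standard}
Every reductive group is equivalent to a standard one.
\end{proposition}

\begin{proof}
Let $Q\subset\Pi$ be the root and weight lattices, so that $\sX=\Pi\times_{\Pi/Q}\sX/Q$. Localize at $p$. The two torsion conditions say that $F=(\sX/Q)_{(p)}$ is free and maps onto $(\Pi/Q)_{(p)}$. Since $p$ is good, the latter is the sum of the cyclic groups $\ZZ_{(p)}/m$ over the components of type $A_{m-1}$ with $p\mid m$.

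Lifts to $F$ of the standard generators of these groups are independent modulo $p$. Extend them to a basis of $F$, and adjust the new vectors so that they map to zero. This identifies $\sX_{(p)}$, with its roots and coroots, with $\sX'_{(p)}$ for a standard group $G'$. The lattice $\sX\cap\sX'$ contains the roots and has index prime to $p$ in both $\sX$ and $\sX'$. It defines a common \'etale quotient of $G$ and $G'$.
\end{proof}

\subsection{The commuting scheme in codimension one}
Fix a maximal torus $T\subset G$. Let $U\subset\frg\times\frg$ be the open set where at least one of $X,Y$ is regular semisimple. The following count is well known, compare \cite{Ri,Le}.

\begin{proposition}\label{prop:dim}
The scheme $\cC_G$ has dimension $\dim G+r$. It has exactly one component of this dimension, and this component meets $U$. The singular locus of $\cC_G$ has dimension at most $\dim G+r-2$.
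\end{proposition}

\begin{proof}
We may assume that $G$ is standard. Then adjoint orbits are separable, and each Levi subalgebra has finitely many nilpotent orbits \cite[\S2]{Ja}. Conjugate $X$ so that its Jordan decomposition is $s+n$ with $s\in\frt$. Let $\Psi$ be the set of roots whose differentials vanish on $s$. The set $\Psi$ and the orbit of $n$ in the centralizer of $s$ divide $\cC_G$ into finitely many pieces.

As $p$ is pretty good, $s$ varies in a space of dimension $r-\operatorname{rk}\Psi$. The element $Y$ varies in $\frg_X$, which has dimension $\dim G-\dim G\cdot X$. So the piece has dimension at most $\dim G+r-\operatorname{rk}\Psi$. The piece with $\Psi=\emptyset$ is irreducible of dimension $\dim G+r$ and lies in $U$.

Over the open set $\{\dim\frg_X=r\}$ the scheme $\cC_G$ is a vector bundle, hence smooth, and the same holds for $Y$. If $\operatorname{rk}\Psi=1$ and $n\ne0$, then $\dim\frg_X=r$. If $\operatorname{rk}\Psi=1$ and $n=0$, the piece is irreducible and $Y$ is regular semisimple at its general point. This bounds the singular locus.
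\end{proof}

Put $S_G=k[\frg\times\frg]$ and $c=\dim G-r$, the codimension of $\cC_G$. We say that a finitely generated $S_G$-module $M$ is \emph{MCM} if it is supported on $\cC_G$ and $\Ext^j_{S_G}(M,S_G)=0$ for $j\ne c$. Thus $M$ is zero or Cohen--Macaulay of pure dimension $\dim G+r$. Direct summands and external products of MCM modules are MCM. By the proposition, an MCM module embeds in its restriction to $U$. Depth sensitivity of the Koszul complex gives $A_i^G=0$ for $i>r$.

\subsection{Interfaces and their composition}
Formula \eqref{eq:K} defines algebras $S_H\subset K_H$ for any linear algebraic group $H$, contravariantly in $H$. We put $\frh^*\subset\Lambda^\bullet\frh^*$ in cohomological degree $-1$. There is also an internal grading, in which the entries of $X,Y$ have degree $1$ and the exterior generators have degree $2$.

For reductive $G$, let $\cD_G$ be the derived category of bounded below, graded, $G_{\ad}$-equivariant dg $K_G$-modules whose total cohomology is finitely generated over $S_G$. Since $K_G$ lives in non-positive degrees, truncations exist in $\cD_G$. In particular, an object with cohomology only in degree zero is determined by that cohomology. We suppress shifts of the internal grading when they play no role.

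Let $P\subset G$ be parabolic with Levi quotient $L$, and let $\fru$ be the kernel of $\frp\to\frl$. We have maps $K_L\to K_P\leftarrow K_G$. Filter $K_P$ by the exterior degree along $\fru$, and then filter each layer by the polynomial degree along $\fru$. The subquotients are the $P$-equivariant dg modules
\begin{equation}\label{eq:layers}
K_L\otimes\operatorname{Sym}^a(\fru^*\oplus\fru^*)\otimes\Lambda^b\fru^*[b].
\end{equation}
Thus $K_P\otimes_{K_L}-$ preserves quasi-isomorphisms.

We define $\sE_P^G:\cD_L\to\cD_G$ by \eqref{eq:E}, where induction is taken between the images of $P$ and $G$ in $G_{\ad}$. The algebra $K_G$ acts through its natural map to $\Ind_P^GK_P$. This action is strict if $R\Ind$ is computed by the standard cochain complex of the group. The categories and the functors depend only on the equivalence classes of the groups. Geometrically, consider the proper map
\[
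\pi:V_P=G\times^P(\frp\times\frp)\longrightarrow\frg\times\frg .
\]
Then $\sE_P^G(M)$ is the derived direct image of the complex on $V_P$ defined by $K_P\otimes_{K_L}M$. So its cohomology is finitely generated and supported on $\cC_G$. In particular,
\[
\sE_P^G(K_L)=R\pi_*\cK_P,
\]
where $\cK_P$ is the Koszul complex of the section $[X,Y]$ of the vector bundle on $V_P$ with fiber $\frp$. For $\GL_n$ this functor lifts the Hall product of Schiffmann and Vasserot \cite{SV}, and the next proposition is its usual associativity.

\begin{proposition}\label{prop:comp}
Let $Q\subset L$ be parabolic, with preimage $Q'\subset P$. Then $\sE_P^G\circ\sE_Q^L\cong\sE_{Q'}^G$. Also $\sE_{P\times G'}^{G\times G'}(M\boxtimes M')\cong\sE_P^G(M)\boxtimes M'$.
\end{proposition}

\begin{proof}
We have $K_{Q'}=K_P\otimes_{K_L}K_Q$ and $P/Q'=L/Q$. For an equivariant dg $K_Q$-module $N$ there is a natural map
\[
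K_P\otimes_{K_L}R\Ind_Q^LN\longrightarrow R\Ind_{Q'}^P(K_P\otimes_{K_L}N).
\]
On the subquotients \eqref{eq:layers} it is the tensor identity, so it is a quasi-isomorphism. Now apply $R\Ind_P^G$ and use the transitivity of induction. The second assertion is clear.
\end{proof}

\subsection{Duality}
For $H=G,P$ or $L$, let $\Omega_H=S_H\otimes\det\frh^*[\dim H]$ be the last term of $K_H$, and put $\DD_H=R\Hom_{S_H}(-,\Omega_H)$. The wedge product gives an isomorphism $K_H\cong\Hom_{S_H}(K_H,\Omega_H)$ of dg $K_H$-modules.

\begin{proposition}\label{prop:dual}
For a finitely generated dg module $M\in\cD_L$ there is an isomorphism $\DD_G\sE_P^G(M)\cong\sE_P^G(\DD_LM)$ in the derived category of equivariant graded $S_G$-modules. For $M=K_L$ it is a self-duality of $R\pi_*\cK_P$, induced by the wedge product on $\cK_P$.
\end{proposition}

\begin{proof}
By the Hilbert syzygy theorem, $M$ has a finite resolution by equivariant dg modules that are finite and free over $S_L$. So we may assume that $M$ is finite and free over $S_L$. The self-duality of $K_H$ gives $\Hom_{S_H}(-,\Omega_H)=\Hom_{K_H}(-,K_H)$ on dg $K_H$-modules. Since $K_P$ is free over $K_L$ as a graded module,
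\[
\DD_P(K_P\otimes_{K_L}M)=\Hom_{K_L}(M,K_P)=K_P\otimes_{K_L}\DD_LM.
\]
The variety $V_P$ has dimension $\dim G+\dim P$. Its canonical bundle is associated with
\[
\det(\frg/\frp)^*\otimes(\det\frp^*)^{\otimes2}\cong\det\frp^*,
\]
placed in internal degree $2\dim P$. Hence $\Omega_P[\dim G]$ and $\Omega_G[\dim G]$ are the dualizing complexes of $V_P$ and of $\frg\times\frg$. The assertion is now equivariant Grothendieck duality for $\pi$, see \cite{Ha}.
\end{proof}

\begin{corollary}\label{cor:crit}
Suppose that all $A^L_i$ are MCM and all $\sE_P^G(A_i^L)$ are connective. Then all $\sE_P^G(A_i^L)$ are MCM modules in degree zero, and
\begin{equation}\label{eq:homology}
H^{-i}\bigl(\sE_P^G(K_L)\bigr)\cong\sE_P^G(A_i^L).
\end{equation}
\end{corollary}

\begin{proof}
Write $F^\dagger=\DD F[-r]$ for either group. This duality preserves MCM modules. So $\DD_LK_L\cong K_L$ gives $(A_i^L)^\dagger\cong A^L_{r-i}$. Put $F=\sE_P^G(A_i^L)$. By the proposition, both $F$ and $F^\dagger$ are connective.

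Up to the internal grading, $F^\dagger=R\Hom(F,S_G)[c]$. Since $F$ is connective and supported in codimension at least $c$, the complex $F^\dagger$ has no cohomology in negative degrees. By symmetry the same holds for $F$. So both are modules, and $F$ is MCM. To get \eqref{eq:homology}, apply $\sE_P^G$ to the filtration of $K_L$ by its truncations.
\end{proof}

\subsection{Interfaces over the generic locus}
Choose $T\subset L\subset P$, and put $\frT=U\cap(\frt\times\frt)$. The group $W$ acts freely on $\Sigma=G/T\times\frT$.

\begin{proposition}\label{prop:generic}
The following statements hold over $U$.
\begin{enumerate}
\item The zero scheme of $[X,Y]$ in $V_P$ is $G\times^{N_L(T)}\frT=\Sigma/W_L$. It is an \'etale cover of $\cC_G\cap U=\Sigma/W$.
\item Naturally in $M\in\cD_L$, the sheaf $H^j(\sE_P^GM)$ is the direct image of the sheaf on $G\times^{N_L(T)}\frT$ induced from $H^j(M)|_\frT$.
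\item Restriction to $K_T$ gives isomorphisms
\[
A_i^L|_\frT\cong\cO_\frT\otimes\Lambda^i\frt^*,\qquad H^{-i}(R\pi_*\cK_P)\cong(\cO_\Sigma\otimes\Lambda^i\frt^*)^{W_L}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By symmetry we may work where $X$ is regular semisimple. The map $P\times^{N_L(T)}\frt^{\rm reg}\to\frp\cap\frg^{\rm rs}$ is bijective and \'etale, hence an isomorphism. Over this set, $\ad X$ splits the trivial bundle $\frp$ into its kernel, which is a Cartan subalgebra, and its image, on which it is invertible. The section $[X,Y]$ is linear in $Y$, so its zero scheme is the kernel bundle. This proves (1).

Moreover, $K_P$ is there the tensor product of two factors: the Koszul resolution of the kernel bundle, and the exterior algebra of the dual of the kernel with zero differential. The same applies to $K_L$. This proves (3).

For (2), write $\frp=\frl\oplus\fru$. Then $K_P\otimes_{K_L}M$ is the Koszul complex of the $\fru$-components of $[X,Y]$ on $S_P\otimes_{S_L}M$. These components are affine functions of the $\fru$-component of $Y$, with invertible linear part $\ad X|_\fru$. Hence the cohomology is the pull-back of $H^\bullet(M)$ to the zero scheme. By (1), the map $\pi$ is finite on this scheme.
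\end{proof}

\section{Categorical aspects of closed interfaces}\label{sec:cats}

In this section we compare the two cuts and prove

\begin{theorem}\label{thm:conn}
For every parabolic subgroup $P\subset G$, the complex $\sE_P^G(K_L)$ is connective.
\end{theorem}

For $P=B$ over $\mathbb C$ this follows from \cite{Gi}. The description of such complexes as categorical traces is developed in \cite{BCHN}. The idea of bounding a trace with a tilting generator, and of combining the bound with duality, was used by Propp \cite{Pr} for coherent Springer sheaves and their parabolic analogs. He works with the noncommutative Springer resolution of Bezrukavnikov and Mirkovi\'c. For small primes we use the exotic tilting sheaves of Mautner and Riche instead.

By proposition~\ref{prop:standard} we may assume throughout this section that $G$ is standard. All functors are derived.

\subsection{Generators for full flags}
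Fix a Borel subgroup $B\subset P$ and put $\tg_P=G\times^P\frp$, $\tg=\tg_B$. The map $\tg\to\frt$ is smooth, and its zero fiber is the Springer resolution $\widetilde{\mathcal N}$. We regard $R=k[\frt]$ as a ring of functions on $\tg$. For a simple reflection $s$ with minimal parabolic subgroup $P_s$, let $q_s:\tg\to\tg_{P_s}$ be the projection, and put $\Xi_s=q_s^*q_{s*}$. The group $\mathbb G_m$ dilates the fibers of $\tg\to G/B$.

\begin{theorem}[{\cite[\S4]{MR1}, \cite[Theorem 1.4]{MR2}}]\label{thm:MR}
There is a class $\cT$ of objects of $D^b\mathrm{Coh}^{G\times\mathbb G_m}(\tg)$, namely the Bott--Samelson objects and their grading shifts, with the following properties.
\begin{enumerate}
\item It generates this category under shifts, cones and direct summands.
\item It is preserved by the functors $\Xi_s$.
\item Its members restrict to tilting exotic sheaves on $\widetilde{\mathcal N}$, that is, to exotic sheaves with both a standard and a costandard filtration.
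\end{enumerate}
Moreover, if $\Delta$ is a standard and $\nabla$ a costandard exotic sheaf, then $\Ext^j(\Delta,\nabla)=0$ for $j>0$ in the non-equivariant category $D^b\mathrm{Coh}(\widetilde{\mathcal N})$.
\end{theorem}

In the rest of this section all morphisms are non-equivariant. For $\cF,\cF'\in\cT$ put $C=R\Hom(\cF,\cF')$. The complex $C\otimes^L_Rk$ computes morphisms between the restrictions to $\widetilde{\mathcal N}$, so it is connective. The cohomology of $C$ is finitely generated over $k[\frg]$, so its grading is bounded below. The graded Nakayama lemma, applied to the top cohomology of $C$, gives
\begin{equation}\label{eq:ext}
\Ext^j(\cF,\cF')=0,\qquad j>0,\quad \cF,\cF'\in\cT.
\end{equation}

\subsection{Generators for partial flags}
Let $\partial_s:R\to R^s$ be the Demazure operator, and let $\partial_L$ be the product of these operators along a reduced word for the longest element of $W_L$. Since $p$ is not a torsion prime for $L$, the ring $R$ is free over $R^{W_L}$ and the pairing $\partial_L(ab)$ is perfect \cite{De}. We also need the formula
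\begin{equation}\label{eq:rank1}
q_{s*}\cO=R\otimes_{R^s}\cO .
\end{equation}
To see it, note that $\tg$ is the zero divisor of a section of the relative tangent bundle of the $\mathbb P^1$-bundle $G\times^B\frp_s\to\tg_{P_s}$. Hence $q_{s*}\cO$ is a sheaf, and its quotient by $\cO$ is free on one generator of degree $1$. An element of $R$ maps to zero in this quotient exactly when it is $s$-invariant, as one checks over $\frg^{\rm rs}$. So a linear form $a$ with $\partial_sa=1$ maps to a nonzero constant. Thus $1,a$ is a basis of both sides of \eqref{eq:rank1}.

\begin{proposition}\label{prop:gen}
There is a $G$-equivariant perfect complex $\cE$ on $\tg_P$ that generates $D^b\mathrm{Coh}(\tg_P)$ under shifts, cones and summands, and for which $R\Hom(\cE,\cE)$ is connective.
\end{proposition}

\begin{proof}
Let $q:\tg\to\tg_P$ be the projection and put $\Xi=q^*q_*$. Fix $\cF\in\cT$. We show that $\Xi\cF$ is a direct summand of a member of $\cT$. The argument imitates the splitting of the longest Soergel bimodule from a Bott--Samelson bimodule.

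Consider $Z=\tg\times_{\tg_P}\tg$. The locus where the two flags are in relative position $w\in W_L$ is a vector bundle with fiber $\mathfrak b\cap w\mathfrak b$ over a $G$-orbit of dimension $\dim G/B+\ell(w)$. So it is irreducible of dimension $\dim G$, and it meets the regular semisimple locus, where $Z$ is \'etale over $\frg$. It follows that $Z$ is a reduced local complete intersection of the expected dimension. By base change, $\Xi$ is the integral transform with kernel $\cO_Z$.

The ring $R\otimes_{R^{W_L}}R$ acts on $\cO_Z$, and $a\otimes b$ acts on $\Xi\cF$ by $a\cdot\Xi(b)$. Let $I$ be the set of elements of this ring whose action on $\Xi\cF$ factors through a member of $\cT$. We must show that $1\in I$.

Let $e=\sum a_j\otimes a_j^\vee$, where $a_j$ and $a_j^\vee$ are dual bases for $\partial_L$. Then $(a\otimes1-1\otimes a)e=0$ for all $a\in R$. So $e$ vanishes on every component of $Z$ other than the diagonal. As $Z$ is reduced, $e$ annihilates the ideal of the diagonal. Hence the action of $e$ on $\Xi\cF$ factors through $\cF$, and $e\in I$.

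Next, let $f=\sum a\otimes b\in I$ and let $s\in W_L$ be simple. The object $\Xi\cF$ and its endomorphisms $\Xi(b)$ are pulled back along $q_s$. By \eqref{eq:rank1} we get $\Xi_s\Xi\cF=R\otimes_{R^s}\Xi\cF$, and $\Xi_s(f)$ acts on it by $\sum a\otimes\Xi(b)$. Therefore the composition
\[
\Xi\cF\xrightarrow{\ 1\otimes-\ }\Xi_s\Xi\cF\xrightarrow{\ \Xi_s(f)\ }\Xi_s\Xi\cF\xrightarrow{\ \partial_s\otimes1\ }\Xi\cF
\]
is the action of $(\partial_s\otimes1)f$. Since $\Xi_s$ preserves $\cT$, this element lies in $I$. We conclude that $1=(\partial_L\otimes1)e\in I$.

Adjunction and \eqref{eq:ext} now show that $R\Hom(q_*\cF,q_*\cF')=R\Hom(\Xi\cF,\cF')$ is connective for all $\cF,\cF'\in\cT$.

The category $D^b\mathrm{Coh}(\tg)$ is generated by finitely many equivariant line bundles. By theorem~\ref{thm:MR}(1) it is generated by finitely many $\cF_i\in\cT$. Put $\cE=\bigoplus q_*\cF_i$. The thick subcategory generated by $\cE$ is the one generated by the image of $q_*$. By the projection formula it is a tensor ideal, and it contains $q_*\cO$, which has full support. By Thomason's classification of thick tensor ideals \cite{Th}, it is the whole category.
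\end{proof}

\subsection{Comparison of the two cuts}\label{sec:log}
A standard group has a representation $\rho$ whose trace form on $\frg$ is non-degenerate \cite[I.5.3]{SS}. Following \cite{BR}, let $\lambda(g)\in\frg$ be the orthogonal projection of $\rho(g)-1$. The map $\lambda:G\to\frg$ is equivariant, sends $1$ to $0$, and is \'etale at $1$. It maps $P$ to $\frp$, because these are the attracting sets of the same cocharacter. Let $u_g\in\operatorname{End}(\frg)$ be its differential at $g$, in the right trivialization of the tangent bundle. Differentiating the identity $\lambda(hgh^{-1})=\Ad_h\lambda(g)$ in $h$ gives
\begin{equation}\label{eq:log}
[X,\lambda(g)]=u_g(X-\Ad_gX).
\end{equation}

\begin{proof}[Proof of theorem~\ref{thm:conn}]
Let $\gamma:G\times\tg_P\to\tg_P\times\tg_P$ be the map $(g,y)\mapsto(y,gy)$, and let $\cO_\Delta$ be the structure sheaf of the diagonal. We compute $R\Gamma(\gamma^*\cO_\Delta)$ in two ways.

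\emph{The transversal cut.} The complex $\mathcal G=\cE^\vee\boxtimes\cE$ is a compact generator of the derived category of quasi-coherent sheaves on $\tg_P\times\tg_P$. So this category is equivalent to that of dg modules over $R\Hom(\mathcal G,\mathcal G)$, see \cite{BV}. This dg algebra is connective, and so is the module
\[
R\Hom(\mathcal G,\cO_\Delta)=R\Hom(\cE,\cE).
\]
The module therefore has a semi-free resolution with generators in non-positive degrees. Thus $\cO_\Delta$ is a sequential homotopy colimit of iterated extensions of direct sums of objects $\mathcal G[j]$ with $j\ge0$. Since $\cE$ is equivariant,
\[
R\Gamma(\gamma^*\mathcal G)=k[G]\otimes R\Hom(\cE,\cE),
\]
which is connective. Hence $R\Gamma(\gamma^*\cO_\Delta)$ is connective.

\emph{The concentric cut.} The diagonal is defined by the equality of the two points of $G/P$, followed by the vanishing of the section $X-X'$ of the bundle $\frp$. The map $G\times\tg_P\to G/P\times G/P$ is smooth, and the first condition cuts out
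\[
V'_P=G\times^P(\frp\times P).
\]
So $\gamma^*\cO_\Delta$ is the Koszul complex $\cK'_P$ of the section $X-\Ad_gX$ of the bundle $\frp$ on $V'_P$. Since $\frg\times G$ is affine, the direct image of $\cK_P'$ on $\frg\times G$ is connective.

\emph{Passage to the Lie algebra.} Inside $G\times G/P$ we have closed subschemes
\[
G\times^PP\subset G\times_{\frg}\tg_P ,
\]
where the fiber product is taken along $\lambda$. Over the \'etale locus of $\lambda$ both are smooth of dimension $\dim G$, so the first is a union of connected components of the second. The remaining components are proper over this locus. They miss the fiber over $1$, because the first subscheme already contains $\{1\}\times G/P$.

So there is a neighborhood $G_1$ of $1$ on which $\lambda$ is \'etale and the two subschemes coincide. Over $\frg\times G_1$, the variety $V'_P$ is then the base change of $V_P$ along $\mathrm{id}\times\lambda$. There $u_g$ is an automorphism of the bundle $\frp$, and \eqref{eq:log} identifies $\cK'_P$ with the pull-back of $\cK_P$. By flat base change, $R\pi_*\cK_P$ is connective near the origin. Its cohomology is graded, so it is connective everywhere.
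\end{proof}

\section{Defects and Koszul homology}\label{sec:defects}

In this section we evaluate the bubbles and carry out the induction. For a parabolic subgroup $P\subset G$ we write
\[
A=\bigoplus_iA_i^G,\qquad \tA=\bigoplus_i\tA_i,\qquad \tA_i=H^{-i}(R\pi_*\cK_P).
\]
Thus $\tA$ is an $A$-module. The map $K_G\to K_P$ induces $\eta:K_G\to R\pi_*\cK_P$. By proposition~\ref{prop:generic}, over $U$ the map $\eta:A\to\tA$ is the inclusion
\[
(\cO_\Sigma\otimes\Lambda^\bullet\frt^*)^W\subset(\cO_\Sigma\otimes\Lambda^\bullet\frt^*)^{W_L}.
\]

\subsection{Values on bubbles}

\begin{proposition}\label{prop:trace}
There is an equivariant $A$-linear map $\tau:\tA\to A$ that preserves both gradings and whose restriction to $U$ is $\sum_{w\in W/W_L}w$.
\end{proposition}

\begin{proof}
Both $K_G$ and $R\pi_*\cK_P$ are self-dual, by proposition~\ref{prop:dual}. Let $\tau=\DD_G\eta$. It is equivariant and preserves the gradings. Multiplication by a cycle of $K_G$ commutes with $\eta$, and it is its own transpose for both wedge pairings, up to the Koszul sign. Hence $\tau$ is $A$-linear on homology.

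Take an \'etale neighborhood in $U$ of a point of $\cC_G\cap U$, over which the cover $\Sigma/W_L\to\Sigma/W$ splits. There $\cK_P$ is the direct sum of complexes supported on the sheets. Their supports are disjoint, so the self-duality preserves each of them. Thus $R\pi_*\cK_P=\bigoplus_\nu F_\nu$ with $F_\nu$ self-dual.

By proposition~\ref{prop:generic}, each component $\eta_\nu:K_G\to F_\nu$ is a quasi-isomorphism. So is its dual $\tau_\nu$. Then $\tau_\nu\eta_\nu$ is an $A$-linear automorphism of $A$ on this neighborhood, that is, multiplication by an invertible function $v_\nu$.

The trace form of a finite \'etale cover is perfect. So over $U$ the map $\tau:\tA_0\to A_0$ has the form $f\mapsto\sum_ww(vf)$ for a unique function $v$ on $\Sigma/W_L$. Its restrictions to the sheets are the $v_\nu$. Hence $v$ is invertible, and the same formula describes $\tau$ on all of $\tA$ over $U$.

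Finally, invertible functions on $\Sigma$ are constant. Indeed, the complement of $\frT$ in $\frt\times\frt$ has codimension at least two. Also, an invertible function on $G$ is a multiple of a character, and a character that is trivial on $T$ is trivial. It remains to divide $\tau$ by the constant $v$.
\end{proof}

The next statement is the analog of the transfer argument in group cohomology.

\begin{corollary}\label{cor:bubble}
If $[W:W_L]$ is invertible in $k$, then $A_i^G$ is an equivariant direct summand of $\tA_i$.
\end{corollary}

\begin{proof}
The element $\tau(1)\in A_0^G$ has degree zero, so it is a constant. Restriction to $U$ shows that it equals $[W:W_L]$. By linearity, $\tau\eta$ is multiplication by this constant.
\end{proof}

\subsection{Values on bubbles with an odd insertion}

\begin{proposition}\label{prop:GL}
Let $G=\GL_m$ with $m\ge2$. Suppose that the hypotheses of corollary~\ref{cor:crit} hold for all proper parabolic subgroups of $G$. Write $A_i=A_i^G$. Then
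\begin{enumerate}
\item there is an equivariant exact sequence $0\to A_0\to A_1\to\dots\to A_m\to0$;
\item every $A_i$ is MCM;
\item the isomorphism of theorem~\ref{thm:middle} holds for $0<i<m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta\in\frg^*$ be the trace. It is an invariant cycle of $K_G$. Choose a linear complement $\mathfrak s$ to $k\theta$ in $\frg^*$; it need not be $G$-stable. Let $A'$ be the homology of the dg subalgebra $S_G\otimes\Lambda^\bullet\mathfrak s$. Then
\begin{equation}\label{eq:theta}
A=A'\otimes\Lambda^\bullet(k\theta)=A'\oplus A'\theta .
\end{equation}
So multiplication by $\theta$ is an exact differential on $A$. Since $A_i=0$ for $i>m$, this proves (1).

For (2), take $P$ with $L=\GL_{m-1}\times\GL_1$. Let $\vartheta\in\frp^*$ be the projection to $\mathfrak{gl}_1$. It is a $P$-invariant cycle of $K_P$, so it defines a class in $\tA_1$ of internal degree $2$. The part of $A_1$ of internal degree $2$ consists of the linear forms that vanish on all commutators. It is spanned by $\theta$, so $\tau(\vartheta)$ is a multiple of $\theta$.

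Let $\theta_1,\dots,\theta_m$ be the standard basis of $\frt^*$. Over $U$ the class $\vartheta$ is $\theta_m$, and its image under $\tau$ is $\theta_1+\dots+\theta_m$. This is the restriction of $\theta$, and it is nonzero in every characteristic. Hence $\tau(\vartheta)=\theta$, and
\[
\tau(a\vartheta)=a\theta,\qquad a\in A.
\]
By \eqref{eq:theta}, the composition
\[
A'_i\xrightarrow{\ a\mapsto a\vartheta\ }\tA_{i+1}\xrightarrow{\ \tau\ }A_{i+1}\longrightarrow A'_i\theta
\]
is an isomorphism of $S_G$-modules. The module $\tA_{i+1}$ is MCM by corollary~\ref{cor:crit}. So its summand $A'_i$ is MCM, and therefore $A_i\cong A'_i\oplus A'_{i-1}$ is MCM.

For (3), take $P$ with $L=\GL_{m-i}\times\GL_i$. By \eqref{eq:homology} and the K\"unneth formula,
\[
\tA_i=\bigoplus_{a+b=i}\sE_P^G\bigl(A_a^{\GL_{m-i}}\boxtimes A_b^{\GL_i}\bigr).
\]
Let $E$ be the summand with $a=0$. Let $\phi:A_i\to E$ be the corresponding component of $\eta$, and let $\psi:E\to A_i$ be the restriction of $\tau$. Both maps are equivariant and graded.

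Let $\ell\subset\Lambda^i\frt^*$ be the line spanned by $\theta_{m-i+1}\wedge\dots\wedge\theta_m$. By proposition~\ref{prop:generic}, we have $E=(\cO_\Sigma\otimes\ell)^{W_L}$ over $U$. There $\phi$ is the projection to $\ell$ in the decomposition
\[
\Lambda^i\frt^*=\bigoplus_{w\in W/W_L}w\ell ,
\]
and $\psi$ is the sum over $W/W_L$. So the two maps are mutually inverse over $U$. Both $A_i$ and $E$ are MCM, so they embed in their restrictions to $U$. Hence $\phi$ and $\psi$ are mutually inverse.
\end{proof}

\subsection{The induction}
The splitting used for part (2) need not be equivariant, so we cannot apply further interfaces to it. Parts (1) and (3) are equivariant, and they take its place.

Call $M\in\cD_L$ \emph{admissible} if $\sE_P^G(M\boxtimes K_{L''})$ is connective whenever $P$ is a parabolic subgroup of a reductive group $G$ whose Levi quotient is identified, up to equivalence, with a product $L\times L''$. The factor $L''$ may be trivial. Theorem~\ref{thm:conn} says that $K_L$ is admissible. Direct summands of admissible objects are admissible. By proposition~\ref{prop:comp}, the functors $\sE$ take admissible objects to admissible objects.

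\begin{theorem}\label{thm:ind}
For every reductive group $L$, all the modules $A_i^L$ are MCM and admissible.
\end{theorem}

\begin{proof}
We use induction on the semisimple rank of $L$. Once the theorem is known for a group, corollary~\ref{cor:crit} applies to every parabolic subgroup with that Levi quotient. By proposition~\ref{prop:standard} we may assume that $L$ is standard. Fix $G,P,L''$ as in the definition of admissibility. For a bounded complex $C$, let $t(C)$ be the least integer $t\ge0$ such that $H^j(C)=0$ for all $j>t$.

\emph{Case 1: $L$ is a torus.} Then $A^L_i=S_L\otimes\Lambda^i\frl^*$ is a sum of copies of $A_0^L$, and it is MCM. Put $F(M)=\sE_P^G(M\boxtimes K_{L''})$. The cone of $K_L\to A_0^L$ is an iterated extension of the objects $A^L_i[i+1]$ with $i\ge1$. Since $F(K_L)$ is connective,
\[
t(FA_0^L)\le\max\{0,\ t(FA^L_0)-2\}.
\]
Hence $t(FA_0^L)=0$.

\emph{Case 2: $L$ has a simply connected quasi-simple factor.} The characteristic is very good for this factor. The table \eqref{eq:table} gives a proper parabolic subgroup $Q\subset L$, with Levi quotient $L_0$, such that $[W_L:W_{L_0}]$ is invertible in $k$. By corollary~\ref{cor:bubble} and \eqref{eq:homology}, the module $A_i^L$ is an equivariant summand of $\sE_Q^L(A_i^{L_0})$. The latter is MCM and admissible by the induction hypothesis.

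\emph{Case 3: $L=\GL_m\times L'$ with $m\ge2$.} The induction hypothesis applies to $L'$ and to the proper Levi subgroups of $\GL_m$. So proposition~\ref{prop:GL} is available. Write $A_i=A_i^{\GL_m}$. The homology of $K_L$ is the direct sum of the modules $A_i\boxtimes A_j^{L'}$, and these are MCM. To prove that they are admissible, fix $j$ and consider the triangulated functor
\[
F(M)=\sE_P^G\bigl(M\boxtimes A_j^{L'}\boxtimes K_{L''}\bigr),\qquad M\in\cD_{\GL_m}.
\]
The complex $F(K_{\GL_m})$ is connective, because $A_j^{L'}$ is admissible and $K_{\GL_m}\boxtimes K_{L''}=K_{\GL_m\times L''}$.

Let $0<i<m$. By proposition~\ref{prop:GL}(3), the module $A_i\boxtimes A_j^{L'}$ is the image under an interface of
\[
A_0^{\GL_{m-i}}\boxtimes A_i^{\GL_i}\boxtimes A_j^{L'}.
\]
This is a summand of the Koszul homology of a group of smaller semisimple rank, so it is admissible. Hence $F(A_i)$ is connective for $0<i<m$.

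It remains to bound $a=t(FA_0)$ and $b=t(FA_m)$. By proposition~\ref{prop:GL}(1), the module $A_m$ is quasi-isomorphic to a complex $A_0\to\dots\to A_{m-1}$ placed in degrees $1-m,\dots,0$. On the other hand, the cone of $K_{\GL_m}\to A_0$ is an iterated extension of the objects $A_i[i+1]$ with $1\le i\le m$. These two facts give
\[
b\le\max\{0,\ a-m+1\},\qquad a\le\max\{0,\ b-m-1\}.
\]
The first inequality implies $b\le a$, and then the second forces $a=0$. So $a=b=0$.
\end{proof}

\begin{proof}[Proof of theorems~\ref{thm:main}, \ref{thm:par} and~\ref{thm:middle}]
Theorem~\ref{thm:ind} verifies the hypotheses of corollary~\ref{cor:crit} and of proposition~\ref{prop:GL}. This gives theorems~\ref{thm:par} and~\ref{thm:middle}. The modules in question are nonzero by proposition~\ref{prop:generic}.

In particular, $k[\cC_G]=A_0^G$ is Cohen--Macaulay of pure dimension $\dim G+r$. By proposition~\ref{prop:dim}, the scheme $\cC_G$ is irreducible and smooth in codimension one. Serre's criterion shows that it is normal, and hence integral.
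\end{proof}

\section{Integers, invariants and groups}\label{sec:app}

In this section we prove the three parts of theorem~\ref{thm:app}.

\subsection{Commuting matrices over $\ZZ$}
Let $M$ be the $i$-th Koszul homology module for $\GL_n$ over $\ZZ$, and let $\delta$ be the discriminant of the characteristic polynomial of $X$. Where $\delta$ is invertible, $X$ is diagonalizable \'etale locally. As in proposition~\ref{prop:generic}, the module $M[1/\delta]$ is then a vector bundle on a scheme smooth over $\ZZ$. So for each prime $p$, the $p$-power torsion submodule $N\subset M$ is killed by a power of $\delta$.

Since $M/N$ has no $p$-torsion, the universal coefficient theorem gives inclusions
\[
N/pN\subset M/pM\subset H_i(K_{\GL_n}\otimes\mathbb F_p).
\]
By theorem~\ref{thm:main}, $\delta$ is not a zero divisor on the last module. Hence $N=pN$. As $N$ is killed by a power of $p$, it is zero.

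Thus all the Koszul homology is $\ZZ$-flat, and so it commutes with base change. The commuting scheme is flat over $\ZZ$ with geometrically integral, geometrically normal and Cohen--Macaulay fibers. It is therefore integral, normal and Cohen--Macaulay. This proves (1).

\subsection{Chevalley restriction}
Let $\delta\in k[\frg]^G$ be the discriminant, viewed as a function of $X$. By theorem~\ref{thm:main}, $k[\cC_G]^G$ is a normal domain. By proposition~\ref{prop:generic}(1), the restriction map $k[\cC_G]^G\to k[\frt\times\frt]^W$ becomes an isomorphism after inverting $\delta$. It is finite, because $k[\frt]$ is finite over $k[\frg]^G$. A finite birational extension of a normal domain is trivial. This proves (2).

\subsection{Commuting pairs in the group}
The locus where $\Comm_G$ fails to be normal or Cohen--Macaulay is closed and $G$-stable. Let $(g,h)$ be a commuting pair. The unipotent parts of $g$ and $h$ generate a closed unipotent subgroup $N$. By the Borel--Tits theorem \cite{BT}, there is a parabolic subgroup that contains the normalizer of $N$ and has $N$ in its unipotent radical. Contracting it to a Levi subgroup, we find a pair $(s,t)$ of commuting semisimple elements in the closure of the orbit of $(g,h)$. So it suffices to treat such pairs.

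For a variety $V$ with an action of a group $H$, put $I_H(V)=\{(h,v)\mid hv=v\}$, with its natural scheme structure. Thus $\Comm_G=I_G(G)$. If an equivariant map $V\to V'$ is \'etale at $v$, then $I_H(V)\to I_H(V')$ is \'etale at each point $(h,v)$, because the diagonal of an \'etale map is open. For a subgroup $Z\subset G$ we also have $I_G(G\times^ZZ)=G\times^Z\Comm_Z$.

Take $Z=Z_G(s)$, which is smooth but may be disconnected. The conjugation map $G\times^ZZ\to G$ is \'etale at $(1,s)$, since $\Ad_s-1$ is invertible on $\frg/\operatorname{Lie}Z$. So $\Comm_G$ and $\Comm_Z$ are smoothly equivalent at $(s,t)$. Repeat this inside $Z$ with $t$ in place of $s$, and then translate by the pair $(s,t)$, which is now central. We are reduced to $\Comm_H$ at $(1,1)$, where $H=Z_G(s,t)^\circ$ is connected and reductive.

By \cite[Theorem 1.1]{He}, the characteristic is pretty good for a connected reductive group exactly when the centralizers of all its closed subgroup schemes are smooth. A centralizer in $H$ is an open subgroup of a centralizer in $G$, so $p$ is pretty good for $H$. An equivalence does not change the formal neighborhood of $(1,1)$, so we may assume that $H$ is standard.

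The map $\lambda$ of section~\ref{sec:log} then gives a map $I_H(H)\to I_H(\frh)$ that is \'etale at $(1,1)$. By \eqref{eq:log}, the map $I_H(\frh)\to\cC_H$, $(g,X)\mapsto(X,\lambda(g))$, is \'etale at $(1,0)$. Now theorem~\ref{thm:main} proves (3).

\end{document}
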